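\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A closed hyperbolic four-manifold with a symplectic structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed four-manifolds of constant sectional curvature $-1$ that
admit symplectic forms. They have nonzero Seiberg--Witten invariants, which
disproves a conjecture of LeBrun. The examples are arithmetic and cover a
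compact Coxeter $4$-cube. They are obtained from a product of two surfaces by
three successive branched covers along tori.
\end{abstract}

\maketitle

\section{Introduction}

K\k{e}dra \cite[Corollary 1.12]{Ke} observed that every symplectic form on a
closed negatively curved manifold has a bounded primitive on the universal
cover. He also recorded that, beyond surfaces, no symplectic manifold of
\emph{constant} negative curvature was known, and that none was conjectured to
exist \cite[Remark 1.13(3)]{Ke}. The source is LeBrun's conjecture \cite{Le}
that all Seiberg--Witten invariants of a closed oriented hyperbolic
$4$-manifold vanish. We show that both conjectures are false.
Throughout, \emph{hyperbolic} means of constant curvature $-1$.

\begin{theorem}\label{main}
There is a closed hyperbolic $4$-manifold that admits a symplectic form.

More precisely, let $q=-\sqrt2\,x_0^2+x_1^2+x_2^2+x_3^2+x_4^2$. Every closed
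hyperbolic $4$-manifold whose fundamental group is commensurable with
$O(q;\Z[\sqrt2])$ has a finite cover that admits symplectic forms inducing
each of its two orientations.
\end{theorem}

\begin{corollary}\label{sw}
There are infinitely many closed oriented hyperbolic $4$-manifolds with
$b^+>1$ that have a Seiberg--Witten invariant equal to $\pm1$.
\end{corollary}

These manifolds are symplectically hyperbolic in the sense of \cite{Ke}. They
are Einstein, and by Carlson--Toledo \cite{CT} their fundamental groups are not
K\"ahler groups. We make no claim about other commensurability classes or about
higher dimensions.

\subsection*{Previous results}
LeBrun's conjecture was verified for certain manifolds by Agol--Lin \cite{AL}
and by Battista--Ferrari--Santoro \cite{BFS}, and for the Davis manifold by
Lin--Martelli \cite{LM1}. In the other direction, Martelli \cite{Ma} found a
cusped hyperbolic manifold that is a complement of Lagrangian tori in a product
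of two genus two surfaces. Stover \cite{St} found a hyperbolic orbifold with
underlying space $\mathbb{CP}^2$.

The closest result is due to Lin and Martelli \cite{LM2}, in October 2026. They
constructed closed symplectic $4$-manifolds that carry hyperbolic
\emph{orbifold} metrics with cone angle $\pi$ along a surface. That surface is
not isotopic to a symplectic one, so their method does not reach a hyperbolic
manifold. They trace the difficulty to isotropy groups $\Z_2^2\subset SO(3)$,
which reverse the orientation of the branch locus.

\subsection*{The method}
As in \cite{Ma,LM2}, we compare a hyperbolic polytope with a product of two
polygons. We use one of the Coxeter $4$-cubes classified by Jacquemet and
Tschantz \cite{JT}. It makes $\Sigma\times\Sigma$, with $\Sigma$ of genus two,
into a hyperbolic orbifold. The singular set $R$ is a union of four products of
theta graphs. It is Lagrangian, but it is not a surface: three sheets meet
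along each edge, where the isotropy group is the troublesome $\Z_2^2$.

The main idea is to branch over these three sheets at different times. Write a
theta graph as a circle $C$ together with an edge $e$. A product of two theta
graphs is then the union of
\[
D=C\times C,\qquad X=e\times C,\qquad Y=C\times e,\qquad A=e\times e .
\]
We perturb the product form so that the tori $D$ become symplectic, and branch
over them. In the cover, the annuli $X$ and $Y$ double to Lagrangian tori. We
make these symplectic and branch over them. The squares $A$ now close up to
Lagrangian tori, and we repeat the process once more.

Two things must be proved. At each stage the tori must be orientable so that
all their intersections are positive. Also, the unused part of $R$ must stay
Lagrangian. The two symplectic operations are relative versions of
constructions of Gompf \cite{Go1,Go2} and Auroux \cite{Au}.

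\subsection*{Conventions}
The preimage of a subset in a cover is denoted by the same letter as the
subset, and covers carry the pulled-back orientation. A branched cover is
determined by its unbranched part \cite{Fo}. A form \emph{vanishes on} a
submanifold if its pull-back to that submanifold is zero.

\section{A hyperbolic orbifold structure on $\Sigma\times\Sigma$}\label{orb}

Let $\Sigma$ be the compact genus two Riemann surface $s^2=1-z^6$. It contains
the graphs
\begin{align*}
G_1&=\{z^3\in[0,1]\},& G_2&=\{z^3\in[-1,0]\},\\
G_3&=\{z^3\in[-\infty,-1]\},& G_4&=\{z^3\in[1,\infty]\}.
\end{align*}
Each $G_k$ is a theta graph. Its two vertices lie over $z=0$ if $k=1,2$, and
over $z=\infty$ if $k=3,4$. Each of its three edges passes through one branch
point of $z$, which we call the midpoint of the edge. Put $k^*=5-k$. The graphs
$G_k$ and $G_{k^*}$ meet exactly at their three midpoints, where they cross
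transversally. Also $G_1\cap G_3=G_2\cap G_4=\emptyset$.

Regard the sector $Q=\{0\le\arg z\le\pi/3\}$ of the Riemann sphere as a
quadrilateral with vertices $1,0,e^{i\pi/3},\infty$. Let $Q_k$ be the side
lying under $G_k$. Make $Q$ a reflection orbifold with angles $\pi/3$ at
$Q_1\cap Q_2$ and $Q_3\cap Q_4$, and with right angles at the other two
vertices. Let $T$ be its reflection group. Folding the sphere onto $Q$ gives an
orbifold cover $\Sigma\to Q$ of degree $12$, and the preimage of $Q_k$ is
$G_k$. In particular $\pi_1\Sigma\subset T$.

The $4$-cube $Q\times Q$ has facets $U_i=Q_i\times Q$ and $V_j=Q\times Q_j$.
Consider the cyclic Coxeter diagram
\begin{equation}\label{diagram}
U_1\overset3{\text{---}}U_2\overset4{\text{---}}V_3\overset3{\text{---}}V_4
\overset4{\text{---}}U_4\overset3{\text{---}}U_3\overset4{\text{---}}V_2
\overset3{\text{---}}V_1\overset4{\text{---}}U_1 .
\end{equation}
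The four pairs of opposite facets $U_1U_3$, $U_2U_4$, $V_1V_3$, $V_2V_4$ are to
be disjoint, and all remaining pairs orthogonal. This is the diagram $\Sigma_3$
of \cite{JT}. We check directly that it is realized.

\begin{lemma}\label{cube}
There is a compact Coxeter polytope $P\subset\Hy^4$, with the face lattice of
$Q\times Q$, that has these dihedral angles. Its reflection group $W$ is
commensurable with $O(q;\Z[\sqrt2])$.
\end{lemma}

\begin{proof}
Give opposite facets the Gram entry $-(1+\sqrt2)/2$. In the order
$U_1,V_3,U_4,V_2$, $U_2,V_4,U_3,V_1$, the Gram matrix is
$\left(\begin{smallmatrix}I&-B\\-B^t&I\end{smallmatrix}\right)$, where $B$ is
the circulant matrix with first row
\[
\Bigl(\tfrac12,\ 0,\ \tfrac{1+\sqrt2}2,\ \tfrac1{\sqrt2}\Bigr).
\]
The matrix $B$ is normal, with eigenvalues $1+\sqrt2$, $1$ and
$(-1\pm i)/\sqrt2$. The Gram matrix therefore has eigenvalues
$2+\sqrt2,2,2,2,0,0,0,-\sqrt2$.

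By Vinberg \cite[\S\S2--4]{Vi}, an indecomposable symmetric matrix of signature
$(4,1)$, with unit diagonal and nonpositive off-diagonal entries, is the Gram
matrix of a polyhedron in $\Hy^4$. Its faces correspond to the positive
definite principal submatrices. It is compact if these faces form the face
lattice of a $4$-polytope. Here a set of facets containing an opposite pair is
not positive definite. In \eqref{diagram}, every path labelled $4,3,4$ joins
opposite facets. So a set with no opposite pair has components of types
$A_1,A_2,B_2,B_3,F_4$, and is positive definite. This proves the first
assertion.

Twice the Gram matrix has entries in $\Z[\sqrt2]$. Hence $W$ preserves the
$\Z[\sqrt2]$-lattice spanned by the unit normals, in a five-dimensional
quadratic space over $\mathbb Q(\sqrt2)$. The Galois conjugate of the Gram
matrix is positive semidefinite, and the first four normals are orthonormal. So
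the quadratic form is $\langle1,1,1,1,-\sqrt2\lambda\rangle$ with $\lambda$
totally positive. Such a $\lambda$ is a sum of four squares in
$\mathbb Q(\sqrt2)$. Quaternion multiplication then shows that the form is
isometric to $\lambda q$. Since $W$ is a lattice, the second assertion follows.
\end{proof}

Put $1'=1$, $2'=3$, $3'=2$, $4'=4$. The pairs labelled $4$ in \eqref{diagram}
are the pairs $U_kV_{k'}$. Define
\[
R_k=G_k\times G_{k'},\qquad R=R_1\cup R_2\cup R_3\cup R_4\subset\Sigma\times\Sigma .
\]

\begin{proposition}\label{orbifold}
The space $\Sigma\times\Sigma$ is the quotient of $\Hy^4$ by an
orientation-preserving subgroup of finite index in $W$. The isotropy groups are
trivial off $R$, and have order two at generic points of $R$.
\end{proposition}

\begin{proof}
Identify $P$ with $Q\times Q$ by a face-preserving semialgebraic homeomorphism.
Every label between a $U_i$ and a $V_j$ is even, so there is a surjection
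$\phi\colon W\to T\times T$ matching the generators. The space $\Hy^4$ is
obtained from $W\times P$ by the usual gluing along facets. Hence
$\Hy^4/\ker\phi$ is obtained in the same way from
$(T\times T)\times(Q\times Q)$, and is the universal cover of
$\Sigma\times\Sigma$. Take the subgroup
$\phi^{-1}(\pi_1\Sigma\times\pi_1\Sigma)$.

Since $\pi_1\Sigma$ is torsion-free, the isotropy group over a point of $P$ is
conjugate to the kernel of $\phi$ on the stabilizer of that point in $W$. This
kernel is trivial unless the point lies in some
$U_k\cap V_{k'}=Q_k\times Q_{k'}$. At an interior point of that face, $\phi$
maps a dihedral group of order $8$ onto $\Z_2^2$.
\end{proof}

\section{The branch locus}

\subsection{Labels, coordinates and signs}\label{coords}
For $j=0,1,2$, give the label $j$ to the edges of $G_1$ and $G_4$ through
$z=e^{2\pi ij/3}$, and to the edges of $G_2$ and $G_3$ through
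$z=e^{\pi i/3}e^{2\pi ij/3}$. Then $R_k$ consists of nine squares $(i,j)$. The
square $(i,j)$ of $R_k$ crosses the square $(i,j)$ of $R_{k^*}$ transversally
at its centre. There are no other intersections between different $R_k$.

Let $e_k$ be the edge $0$ of $G_k$, and let $C_k$ be the circle formed by the
edges $1$ and $2$. Put
\[
D_k=C_k\times C_{k'},\quad X_k=e_k\times C_{k'},\quad
Y_k=C_k\times e_{k'},\quad A_k=e_k\times e_{k'} .
\]
Write $D,X,Y,A$ for the unions over $k$.

Two of the circles $C_k$ pass through each point over $z=0$ or $z=\infty$, and
their four half-edges alternate in the cyclic order. At these four points we
change the chart of $\Sigma$, by reparametrizing the polar angle, so that both
circles become straight lines. We use this smooth structure from now on. Fix a
positive area form $\omega_\Sigma$ that is constant in these four charts.

Orient the three edges of $G_k$ from one vertex to the other. At both vertices,
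the labels $0,1,2$ run counterclockwise if $k=1,2$ and clockwise if $k=3,4$.
Orient $C_k$ as $(\text{edge }1)-(\text{edge }2)$ if $k=1,2$, and as
$(\text{edge }2)-(\text{edge }1)$ if $k=3,4$. Then the directions of
$(e_k,C_k)$ form a positive frame at both vertices. So at each vertex of $G_k$
there are linear coordinates $(a,x)$ such that:
\begin{itemize}
\item $\omega_\Sigma=da\wedge dx$;
\item $C_k=\{a=0\}$, oriented by $\partial_x$;
\item $e_k$ is one half of the axis $\{x=0\}$, oriented by $\partial_a$.
\end{itemize}
The coorientations at the two vertices agree. We can therefore extend $a$ to a
submersion near $C_k$ that vanishes on $C_k$, and $x$ to a submersion near
$e_k$ that vanishes on $e_k$. When working near $R_k$, we write $(a,x)$ for
these functions on the first factor, and $(b,y)$ for the corresponding
functions of $G_{k'}$ on the second.

\begin{lemma}\label{signs}
There are signs $\epsilon_k,\epsilon'_k\in\{\pm1\}$ with the following
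property. Multiply the product orientation of $D_k$ by $\epsilon_k$, and those
of both $X_k$ and $Y_k$ by $\epsilon'_k$. Then all points of
$D_k\cap D_{k^*}$, $X_k\cap X_{k^*}$ and $Y_k\cap Y_{k^*}$ are positive
intersections.
\end{lemma}

\begin{proof}
The automorphism $(z,s)\mapsto(e^{2\pi i/3}z,s)$ fixes all vertices and
permutes the labels cyclically. So the three crossings of the oriented edges of
$G_k$ with those of $G_{k^*}$ have a common sign $\mu_k$. Thus
$e_k\cdot e_{k^*}=\mu_k$, and both crossings of $C_k$ with $C_{k^*}$ have sign
$-\mu_k$. For oriented arcs we have
\[
(\gamma_1\times\gamma_2)\cdot(\gamma_3\times\gamma_4)
=-(\gamma_1\cdot\gamma_3)(\gamma_2\cdot\gamma_4).
\]
With the product orientations, all points of $D_k\cap D_{k^*}$ therefore have
sign $-\mu_k\mu_{k'}$. All points of $X_k\cap X_{k^*}$ and of $Y_k\cap Y_{k^*}$
have sign $\mu_k\mu_{k'}$. Choose the signs accordingly, separately for the
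pairs $\{1,4\}$ and $\{2,3\}$.
\end{proof}

\subsection{Homology}

\begin{lemma}\label{hom}
The restriction $H^2(\Sigma\times\Sigma;\R)\to H^2(R;\R)$ is surjective.
\end{lemma}

\begin{proof}
The $R_k$ meet in finite sets, so
$H_2(R;\R)=\bigoplus_k H_1(G_k;\R)\otimes H_1(G_{k'};\R)$. We show that this
space injects into $H_1(\Sigma;\R)^{\otimes2}$. Consider the period map
\[
H_1(\Sigma;\R)\to\C^2=\R^2\otimes_\R\C,\qquad
\gamma\mapsto\Bigl(\int_\gamma\frac{dz}s,\ \overline{\int_\gamma\frac{z\,dz}s}\Bigr).
\]
Put $\alpha=\int_0^1(1-z^6)^{-1/2}dz$ and $\beta=\int_0^1z(1-z^6)^{-1/2}dz$.
Up to a common sign, the edge $j$ of $G_1$ has periods
$2e^{2\pi ij/3}(\alpha,\beta)$. Substituting $z\mapsto-z$ and $z\mapsto1/z$, we
find that $H_1(G_k;\R)$ maps isomorphically onto $v_k\otimes\C$, where
\[
v_1=(\alpha,\beta),\quad v_2=(\alpha,-\beta),\quad
v_3=(\beta,\alpha),\quad v_4=(\beta,-\alpha).
\]
It suffices to show that $v_1\otimes v_1$, $v_4\otimes v_4$, $v_2\otimes v_3$
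and $v_3\otimes v_2$ are linearly independent.

In the basis $v_1,v_4$, the vectors $v_2$ and $v_3$ are proportional to $(m,n)$
and $(n,-m)$, where $m=\alpha^2-\beta^2$ and $n=2\alpha\beta$. Modulo the first
two tensors, the last two are thus proportional to $(-m^2,n^2)$ and
$(n^2,-m^2)$. The weight $(1-z^6)^{-1/2}$ is increasing, so
$\alpha/2<\beta<\alpha$. Hence $0<m<n$, and the tensors are independent.
\end{proof}

\subsection{A tower of covers}\label{tower}
Let $\widehat\Sigma\to\Sigma$ be the connected cover with group
$H_1(\Sigma;\Z_2)$, and put $M_0=\widehat\Sigma\times\widehat\Sigma$. The
preimage in $\widehat\Sigma$ of any closed curve in $\Sigma$ is null-homologous
mod $2$. So there are continuous functions $u_k\colon\widehat\Sigma\to\R$ with
zero set $C_k$, equal to $\pm a$ near each component of $C_k$. Define
\[
M_1=\bigl\{(p_1,p_2,\zeta_1,\dots,\zeta_4)\in M_0\times\C^4:\
\zeta_k^2=u_k(p_1)+iu_{k'}(p_2)\text{ for all }k\bigr\}.
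\]
This is a $\Z_2^4$-cover of $M_0$ branched along $D$. Near $D_k$ it is obtained
by adjoining a square root $\zeta$ of $a+ib$. At the crossings of $D_k$ and
$D_{k^*}$, both square roots are adjoined. These square roots serve as
coordinates and make $M_1$ a smooth manifold.

In the coordinates $(x,y,\zeta)$, the set $X_k$ is
$\{x=0,\ \zeta\in\R\}$ or $\{x=0,\ \zeta\in i\R\}$. The set $Y_k$ is
$\{y=0,\ \zeta\in e^{\pm i\pi/4}\R\}$, for one choice of sign. Hence
\emph{$X_k$ and $Y_k$ are closed smooth surfaces in $M_1$}. They cross each
other transversally over the vertices of $R_k$.

\begin{lemma}\label{XY}
The eight surfaces $X_k,Y_k\subset M_1$ can be oriented so that all their
intersections are positive.
\end{lemma}

\begin{proof}
The set $C_k\cup C_{k^*}$ is the full preimage of two rays from $0$ to
$\infty$. These rays divide the sphere into two sectors, and the interiors of
$e_k$ and $e_{k^*}$ lie over the larger one. The function $u_ku_{k^*}$ changes
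sign exactly across $C_k\cup C_{k^*}$. After changing the signs of $u_3$ and
$u_4$ if necessary, it is therefore positive over the whole larger open sector.
It follows that
\[
\Re\bigl((\zeta_k\overline{\zeta_{k^*}})^2\bigr)
=(u_ku_{k^*})(p_1)+(u_ku_{k^*})(p_2)>0
\quad\text{on }(R_k\cup R_{k^*})\setminus D .
\]
So $\nu=\operatorname{sign}\Re(\zeta_k\overline{\zeta_{k^*}})$ defines a
locally constant function $\nu\colon R\setminus D\to\{\pm1\}$ in $M_1$.

Orient $X_k\setminus D$ and $Y_k\setminus D$ by $\nu$ times the pull-backs of
the orientations in Lemma~\ref{signs}. Along $D_k$, each of these surfaces
folds onto its image. The two sheets of the fold are exchanged by
$\zeta_k\mapsto-\zeta_k$, which reverses $\nu$. So the orientations extend
across $D_k$.

At a point of $X_k\cap X_{k^*}$ or $Y_k\cap Y_{k^*}$ the cover is unbranched,
and $\nu$ has the same value on both sheets. These intersections are positive
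by Lemma~\ref{signs}.

At a point of $X_k\cap Y_k$, choose one of the two sectors of the $\zeta$-plane
lying over the quadrant $A_k$. The function $\nu$ is constant on this closed
sector minus its tip. Let $\mathbf a$ and $\mathbf b$ be vectors along its two
edges, pointing in the directions of increasing $a$ and increasing $b$.
Squaring preserves orientation, so $(\mathbf a,\partial_x,\mathbf b,\partial_y)$
is a positive frame of $M_1$. Up to the common factor $\nu\epsilon'_k$, the
surface $X_k$ is oriented by $(\mathbf a,\partial_y)$ and $Y_k$ by
$(\partial_x,\mathbf b)$. The frame
$(\mathbf a,\partial_y,\partial_x,\mathbf b)$ is an even permutation of the
previous one, so the intersection is positive.
\end{proof}

Let $d_k\in H^1(M_0\setminus R;\Z_2)$ be the class of the double cover given by
$\zeta_k$. Let $Z_k\subset G_k$ be the circle formed by the edges $0$ and $1$.
In $M_0$, the surfaces $Z_k\times C_{k'}$ and $C_k\times Z_{k'}$ bound mod $2$.
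Intersection with bounding chains gives classes $\xi_k$ and $\upsilon_k$ in
$H^1(M_0\setminus R;\Z_2)$. On the meridian of a square $(i,j)$ of $R_k$, the
triple $(d_k,\xi_k,\upsilon_k)$ takes the following values.
\begin{equation}\label{table}
\begin{array}{c|ccc}
 & j=0&j=1&j=2\\ \hline
i=0&(0,0,0)&(0,1,0)&(0,1,0)\\
i=1&(0,0,1)&(1,1,1)&(1,1,0)\\
i=2&(0,0,1)&(1,0,1)&(1,0,0)
\end{array}
\end{equation}
It vanishes on the meridians of the other $R_l$. The twelve classes define a
connected branched cover $M_2\to M_0$ with group $H=\Z_2^{12}$, which factors
through $M_1$.

Meridians of $D$ in $M_1$ project to doubled meridians. So in $M_1$ the class
$\xi_k$ extends to the complement of $X_k$, and $\upsilon_k$ extends to the
complement of $Y_k$. Thus \emph{$M_2\to M_1$ is the fibre product of eight
double covers, branched along the eight surfaces $X_k,Y_k$}.

By Proposition~\ref{orbifold}, $M_0=\Hy^4/\Gamma_0$ with $\Gamma_0$ of finite
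index in $W$. The group $\pi_1(\Hy^4\setminus R)$ is normally generated by
meridians. These project to squares of meridians, which are trivial in $H$.
Hence $\pi_1(M_0\setminus R)\to H$ factors through $\Gamma_0$, and
$M_2=\Hy^4/\Gamma_2$ with $\Gamma_2=\ker(\Gamma_0\to H)$. By Selberg's lemma,
$\Gamma_2$ contains a torsion-free subgroup $\Gamma$ that is normal and of
finite index in $W$. We obtain a tower
\begin{equation}\label{towereq}
M=\Hy^4/\Gamma\longrightarrow M_2\longrightarrow M_1\longrightarrow M_0
\longrightarrow\Sigma\times\Sigma ,
\end{equation}
in which $M$ is a closed oriented hyperbolic manifold. We shall prove that $M$
is symplectic.

\section{Two symplectic lemmas}

Let $N$ be a closed oriented $4$-manifold. A \emph{configuration} in $N$ is a
finite family of closed, oriented, embedded surfaces $F_j$, possibly
disconnected, with the following two properties. The surfaces meet
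transversally and positively, without triple points. Each comes with a
\emph{defining function} $w_j$, that is, a submersion from a neighbourhood of
$F_j$ to $\C$ with zero set $F_j$. Let $\sigma_j=\pm1$ be the locally constant
sign comparing the coorientation of $F_j$ with the one given by $w_j$.

A \emph{square-root cover} is a finite branched cover
$\pi\colon\widetilde N\to N$ that, near each point of $\widetilde N$, is
obtained by adjoining a square root $\zeta_j=r_je^{i\vartheta_j}$ of each $w_j$
vanishing there. Using the $\zeta_j$ as coordinates makes $\widetilde N$ a
smooth manifold. Let $\chi\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$
near $0$ and to $0$ on $[r_0,\infty)$. For small $r_0$, the forms
\[
\tau_j=\sigma_j\,d\bigl(\chi(r_j)\,r_j^2\,d\vartheta_j\bigr)
\]
are smooth and globally defined on $\widetilde N$.

\begin{lemma}\label{cover}
Let $\omega$ be a symplectic form inducing the orientation of $N$ and positive
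on every $F_j$. If $r_0$ is small, then $\pi^*\omega+\delta\sum_j\tau_j$ is
symplectic for all sufficiently small $\delta>0$.
\end{lemma}

\begin{proof}
Put $\tau=\sum\tau_j$. The square of the form is
$\pi^*\omega^2+2\delta\,\pi^*\omega\wedge\tau+\delta^2\tau^2$. By compactness,
it suffices to show that each point has a neighbourhood on which this is
positive for all small $\delta$. The first term is nonnegative everywhere and
positive off the branch locus.

Near $F_j$, the form $\tau_j$ is $2\sigma_j$ times the area form of the
$\zeta_j$-plane. At a point that lies on $F_j$ only, we have
$\pi^*\omega\wedge\tau_j>0$, because $\omega$ is positive on $F_j$. The other
$\tau_i$ are locally pulled back from $N$, so $\pi^*\omega\wedge\tau_i=0$ at
that point. Thus the second term is positive nearby.

Near a point of $F_i\cap F_j$ we have $\tau=\tau_i+\tau_j$, as $r_0$ is small.
There $\pi^*\omega\wedge\tau_j$ is $|\zeta_i|^2$ times a positive form, and
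likewise with $i$ and $j$ exchanged. Finally $\tau^2>0$, because the
intersection is positive.
\end{proof}

Let $L\subset N$ be a finite union of smoothly embedded closed squares, that
is, discs with four corners. We call $L$ \emph{adapted} to the configuration if
the following hold.
\begin{enumerate}
\item[(a)] Each square meets $\bigcup F_j$ exactly in its boundary. Each side
lies in one $F_j$, and adjacent sides lie in different ones. The interior of a
side contains no double point and meets no other square.
\item[(b)] Near a side contained in $F_j$, the restriction of $w_j$ to the
square is a nonzero complex constant times a real function with nonzero
differential.
\end{enumerate}
In particular, $w_j$ maps the part of the square near that side into a ray.

\begin{lemma}\label{perturb}
Let $\omega$ be a symplectic form inducing the orientation of $N$. Suppose that
$\omega$ vanishes on every $F_j$ and on an adapted set $L$, which may be empty.
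Suppose that every component of every $F_j\setminus L$ contains a double point
of the configuration. Then there is a symplectic form, arbitrarily close to
$\omega$, that is positive on every $F_j$ and vanishes on $L$.
\end{lemma}

\begin{proof}
It suffices to find a closed $2$-form that is positive on every $F_j$ and
vanishes on $L$, since we can add a small multiple of it to $\omega$.

Let $\kappa\ge0$ be a $2$-form on $\C$ that is positive at $0$ and has small
support. Put $\eta_0=\sum_j\sigma_jw_j^*\kappa$. This form vanishes on $L$ by
(b). On $F_i$, the $i$-th term vanishes. The other terms are supported near the
double points and are nonnegative, since the intersections are positive. So
$\eta_0\ge0$ on $F_i$, and $\eta_0>0$ on a union $\Delta_i\subset F_i$ of small
closed discs around the double points.

Next we construct a $1$-form $\gamma_i$ on $F_i$ that is zero near the double
points, vanishes on the sides of $L$, and satisfies $d\gamma_i>0$ off the
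interior of $\Delta_i$. Along the interior of a side, take positive coordinates
$(u,t)$ on $F_i$ in which the side is $\{u=0\}$, and cut off the form $u\,dt$.
This achieves positivity near the part of the side outside the interior of
$\Delta_i$. The set where positivity still fails is a compact subset of the
complement of $L$ and the double points. Each component $O$ of this complement
is an oriented open surface that meets the interior of $\Delta_i$. Choose a
compactly supported $2$-form on $O$ that has integral zero, is nonnegative off
the interior of $\Delta_i$, and is large on the bad set. It has a compactly
supported primitive on $O$. Adding these primitives gives $\gamma_i$.

There is a $1$-form $\gamma$ on $N$ that restricts to $\gamma_i$ on each $F_i$
and vanishes on $L$. By a partition of unity, this is a local question. Near
the double points and off the $F_i$, take zero. Near a point of
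$F_i\setminus L$, take any extension. Near an interior point of a side, (b)
gives coordinates $(u,t,w_i)$ in which $L$ is $\{u=0,\ w_i\in\text{a ray}\}$.
There we pull back $\gamma_i$ by the projection to $(u,t)$.

For small $c>0$, the form $\eta_0+c\,d\gamma$ has the required properties.
\end{proof}

\section{Construction of the symplectic form}\label{form}

We now climb the tower \eqref{towereq}.

\subsection*{Step 1: making $D$ symplectic}
There is a closed $1$-form $\theta_k$ on a neighbourhood of
$G_k\cup G_{k^*}\subset\Sigma$ such that:
\begin{itemize}
\item $\theta_k$ is positive on $C_k$, and vanishes on $e_k$ and on $G_{k^*}$;
\item $\theta_k=dx$ near the vertices of $G_k$, and $\theta_k=0$ near the
vertices of $G_{k^*}$.
\end{itemize}
To construct it, pull back a length form on $C_k$ by a tubular retraction that
collapses the short arcs of $e_k$ and $G_{k^*}$ meeting $C_k$. Near the
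vertices, use the form $dx$ and the retraction $(a,x)\mapsto x$. Near each
short arc the result is $df$, with $f=0$ on the arc. Continue it along the edge
as $d(\psi f)$, where $\psi$ is a cut-off function.

Near $R_k\cup R_{k^*}$, consider the closed form
\[
\sum_{l\in\{k,k^*\}}\epsilon_l\;\mathrm{pr}_1^*\theta_l\wedge\mathrm{pr}_2^*\theta_{l'} .
\]
The sets $R_1\cup R_4$ and $R_2\cup R_3$ are disjoint, so this defines a closed
form on a regular neighbourhood of $R$. By Lemma~\ref{hom}, it agrees near $R$
with a closed form $\eta$ on $\Sigma\times\Sigma$. Fix $\varepsilon>0$ so small
that
\[
\omega_0=\mathrm{pr}_1^*\omega_\Sigma+\mathrm{pr}_2^*\omega_\Sigma+\varepsilon\eta
\]
has positive square, and pull $\omega_0$ back to $M_0$. It is positive on the
$D_k$, oriented as in Lemma~\ref{signs}. It vanishes on $X$, $Y$ and $A$. Near
each vertex of $R_k$ we have
\[
\omega_0=da\wedge dx+db\wedge dy+c\,dx\wedge dy,\qquad c=\epsilon_k\varepsilon .
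\]

\subsection*{Step 2: the first cover}
The surfaces $D_k\subset M_0$, with defining functions $a+ib$, form a
configuration with $\sigma_k=-\epsilon_k$. Lemma~\ref{cover} gives a symplectic
form $\omega_1$ on $M_1$. Take $r_0$ so small that the support of $\tau_k$
misses $X_l\cup Y_l\cup A_l$ for $l\ne k$, and meets $A_k$ only inside the
vertex charts. Then $\omega_1$ vanishes on $X$ and $Y$, because the argument of
$\zeta$ is locally constant on $(X\cup Y)\setminus D$. It also vanishes on $A$,
except near the corners.

Near a vertex, write $a+ib=\zeta^2$ with $\zeta=re^{i\vartheta}$, and put
\[
\hat a=a-cy,\qquad \hat b=b+cx,\qquad I=r^4+\varepsilon\delta\chi(r)r^2 .
\]
Since $da\wedge db=d(r^4)\wedge d\vartheta$, expanding
$d\hat a\wedge d\hat b$ gives
\begin{equation}\label{split}
c\,\omega_1=d\hat a\wedge d\hat b-dI\wedge d\vartheta .
\end{equation}
Nondegeneracy gives $dI/dr>0$ for $r>0$. So
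$\hat\zeta=\sqrt{2I}\,e^{i\vartheta}$ is a smooth coordinate on the
$\zeta$-plane, including at the origin, and $dI\wedge d\vartheta$ is its
standard area form.

\subsection*{Step 3: making $A$ Lagrangian again}
The rays $\vartheta\in\frac\pi4\Z$ divide the $\zeta$-plane into eight sectors.
We claim that there is a continuous map $g\colon\C\to\C$ with these properties:
\begin{enumerate}
\item[(i)] $g(-\zeta)=g(\zeta)$, and $g(\zeta)=\zeta^2$ for $r\ge r_0$;
\item[(ii)] $g$ maps each closed sector diffeomorphically onto the same
quadrant as $\zeta^2$ does, and each edge onto the same half-axis;
\item[(iii)] on each closed sector, $g$ pulls back the standard area form to
$dI\wedge d\vartheta$, and is real-linear in $\hat\zeta$ near $0$.
\end{enumerate}

It suffices to define $g$ for $0\le\vartheta\le\pi/4$ and extend it by
reflections. Choose a linear map of determinant one from this sector onto the
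first quadrant. Let $f\colon[0,\pi/4]\to[0,\pi/2]$ be its action on arguments.
Let $\psi(J)\in[0,1]$ be a smooth function equal to $0$ near $J=0$ and to $1$
for $J\ge r_0^4/2$. Put
\[
S(J,\vartheta)=J\bigl((1-\psi(J))f(\vartheta)+2\psi(J)\vartheta\bigr).
\]
If $\psi$ varies slowly as a function of $\log J$, then $|J\psi'(J)|$ is small,
and so $\partial_J\partial_\vartheta S>0$. The equations
\[
I=\partial_\vartheta S,\qquad \varphi=\partial_JS,\qquad g=\sqrt{2J}\,e^{i\varphi}
\]
then define a diffeomorphism from the sector onto the quadrant, with
$dJ\wedge d\varphi=dI\wedge d\vartheta$. It is the chosen linear map of
$\hat\zeta$ near $0$, and it equals $\zeta^2$ for $r\ge r_0$. This proves the
claim.

Let $\lambda(x,y)$ be a cut-off function in the vertex chart, equal to $1$ near
$0$ and independent of $r_0$. In each vertex chart define
\[
h(x,y,\zeta)=\Bigl(x+\lambda\,\frac{\Im g(\zeta)-b}c,\ \
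y+\lambda\,\frac{a-\Re g(\zeta)}c,\ \ \zeta\Bigr),
\]
and let $h$ be the identity elsewhere. We have $|g(\zeta)-\zeta^2|\le2r_0^2$,
and $\varepsilon$ was fixed before $r_0$. So $h$ is a homeomorphism of $M_1$ if
$r_0$ was chosen small enough. By (ii), $h$ preserves every $X_k$ and $Y_k$,
and it preserves their orientations.

Near a vertex, $A$ consists of two opposite sectors in $\{x=y=0\}$. Hence
$h(A)$ consists of the graphs
\begin{equation}\label{graph}
\hat a+i\hat b=g(\zeta)
\end{equation}
over these two sectors. The graphs are smooth up to the corner. They are
Lagrangian by \eqref{split} and (iii). Thus $L=h(A)$ is a union of smoothly
embedded Lagrangian squares.

From now on we modify \eqref{towereq} by composing $M_2\to M_1$ with $h$, and
$M_1\to M_0$ with $h^{-1}$. The map $M_2\to M_0$ does not change, and
$M_2\to M_1$ is still branched along $X\cup Y$. The preimage of $A$ in $M_1$ is
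now $L$.

\subsection*{Step 4: defining functions for $X$ and $Y$}
Condition (a) holds for $L$ and the eight surfaces $X_k,Y_k$, because it held
before we applied $h$. We now choose defining functions satisfying (b). Each
square of $L$ inherits a constant sign $\nu$ from the proof of Lemma~\ref{XY}.
The two squares at a corner have opposite signs.

Near $X_k$, let $E$ be the smooth hypersurface that equals $\{b=0\}$ away from
$D_k$, and near $D_k$ equals the branch $\{\zeta\in\R\}$ or $\{\zeta\in i\R\}$
containing $X_k$. The function $\hat b=b+cx$ is defined near all of $X_k$. Its
restriction to $E$ is $cx$, which cuts out $X_k$ transversally. Along
$X_k\setminus D_k$, coorient $E$ by $\nu\,db$. This coorientation extends
across $D_k$, since $b=2\Re\zeta\,\Im\zeta$ and $\nu$ changes sign there.

We claim that near $X_k$ there is a real submersion $\ell$ with zero set $E$,
inducing this coorientation, such that
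\[
\ell=\nu\hat b\quad\text{on }L .
\]
These conditions are preserved by partitions of unity, after shrinking the
neighbourhood of $X_k$. So it suffices to find $\ell$ locally.
\begin{itemize}
\item Away from $L$ there is nothing to check.
\item Near a side of $L$ where $h$ is the identity, take $\ell=\nu b$.
\item Near any other interior point of a side, take a smooth extension of
$\nu\Im g(\zeta)$ from the sector over which $L$ is a graph. This works by
\eqref{graph} and (ii).
\item At a corner, $g$ is even and $\nu$ has opposite values on the two
opposite sectors. By (iii), $\nu\Im g$ is therefore the restriction to these
sectors of a single linear function of $\hat\zeta$. Take that function.
\end{itemize}

Now $w=\hat b+i\ell$ is a defining function for $X_k$, and
$w=(1+i\nu)\hat b$ on $L$. In the same way we get a defining function $w'$ for
$Y_k$ with $w'=(1+i\nu)\hat a$ on $L$. With the orientations of
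Lemma~\ref{XY}, the $X_k$ and $Y_k$ form a configuration, and $L$ is adapted to
it.

\subsection*{Step 5: the second cover}
Every component of $X_k\setminus L$ contains a point over the centre of a
square $(0,j)$, and this point lies on $X_{k^*}$. The same holds for $Y_k$. By
Lemma~\ref{perturb}, we can make all the $X_k$ and $Y_k$ symplectic while
keeping $L$ Lagrangian. By \S\ref{tower}, $M_2\to M_1$ is a square-root cover
for this configuration. Lemma~\ref{cover} gives a smooth structure and a
symplectic form $\omega_2$ on $M_2$.

Consider $A\subset M_2$, the preimage of $L$. By (b), over the interior of a
side it is the smooth double of the square. At a corner, $(w,w')$ are
coordinates on $M_1$, and each of the two squares is a product of two rays. The
preimage of each square is thus a product of two real lines. The rays lie in
$(1+i)\R$ for one square and in $(1-i)\R$ for the other, so these two planes
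are transverse. Hence $A\subset M_2$ is a closed immersed surface, with
transverse double points over the corners and the centres of the squares. It is
Lagrangian for $\omega_2$, since the forms $\tau_j$ vanish on it by (b).

By \eqref{table}, crossing a side of a square of $A_k$ changes the sheet by
$(0,1,0)$ or $(0,0,1)$. So each component of the immersed surface consists of
four squares and is a torus. The two planes at a point over a corner are
exchanged by the element $\rho_k\in H$ with
$(d_k,\xi_k,\upsilon_k)=(1,0,0)$ and all other coordinates zero. They belong to
different components, so each torus is embedded.

\begin{lemma}\label{Aor}
These tori can be oriented so that all their intersections are positive.
\end{lemma}

\begin{proof}
A connected component of $A\subset M_0$ consists of a square $K\subset A_k$ and
a square $K^*\subset A_{k^*}$, crossing at their centres. Orient them so that
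this crossing is positive. The union of their interiors is simply connected,
and $M_2\to M_0$ is unbranched over it. After choosing one lift of this union,
we can index its lifts by $t\in H$. Give the lift $t$ the pulled-back
orientation multiplied by $(-1)^{\Lambda(t)}$, where
\[
\Lambda=\sum_{l\in\{k,k^*\}}(\xi_l+\upsilon_l+n_ld_l)\colon H\to\Z_2 .
\]
The constants $n_l\in\Z_2$ will be chosen below. Crossing a side changes
$\Lambda$ by $1$, which compensates for the fold. So the tori are oriented. The
crossings over the centre are positive by construction.

At a point over a corner of $K$, let $\Pi$ be one of the two planes, with
either orientation. Consider the sign $\Pi\cdot(\rho_k)_*\Pi$, where the second
plane has the pushed-forward orientation. This sign does not depend on the
choice of $\Pi$ or of its orientation. It is a topological invariant of the
local branched cover with its deck group. By \eqref{table}, it therefore
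depends only on the oriented germ of $(M_0,R)$ at the corner, together with the
labels $(i,j)$.

These germs are isomorphic at all four corners of $K$. Indeed, the
hyperelliptic involution of $\Sigma$ preserves the orientation and the labels,
and it exchanges the two vertices of each theta graph. So all intersections
over the corners of $K$ have the same sign. Changing $n_k$ reverses that sign,
and we choose $n_k$ to make it positive. We choose $n_{k^*}$ in the same way,
independently.
\end{proof}

\subsection*{Step 6: the third cover}
A Lagrangian torus has trivial normal bundle, so it has a defining function. By
Lemma~\ref{Aor}, the tori of $A\subset M_2$ form a configuration. Each of them
contains double points. Lemma~\ref{perturb}, with $L=\emptyset$, makes them all
symplectic.

We check that $M\to M_2=\Hy^4/\Gamma_2$ is a square-root cover for this
configuration. By \eqref{table}, the isotropy of $\Gamma_2$ is trivial at
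generic points of $D$, $X$ and $Y$, and has order two at generic points of $A$.
The fixed set of a nontrivial orientation-preserving elliptic isometry of
$\Hy^4$ is a point or a plane. So every plane fixed by a nontrivial element of
$\Gamma_2$ lies over $A$.

Let $\mathcal B\subset M$ be a small ball centred at a point $p$. It follows
that $\mathcal B\setminus(A\cup\{p\})$ is an unbranched cover of its image in
$M_2$. The image has fundamental group $\Z^n$, generated by meridians, where
$n\in\{0,1,2\}$ is the number of tori through the image of $p$. The fundamental
group of $\mathcal B\setminus(A\cup\{p\})$ is normally generated by meridians,
and these map to doubled meridians. So the cover corresponds to the subgroup
$2\Z^n$, as required.

Lemma~\ref{cover} now gives a smooth structure and a symplectic form on $M$.

\section{The smooth structure is the hyperbolic one}

We changed charts several times. It remains to show that the smooth manifold of
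Step~6 is diffeomorphic to $\Hy^4/\Gamma$, and not merely homeomorphic to it.

Call a set or map \emph{definable} if it is definable in the o-minimal
structure $\R_{\mathrm{an},\exp}$ \cite{DM}. Definable maps include
semialgebraic maps, restrictions of analytic maps to compact boxes, $\exp$,
$\log$, and smooth cut-off functions built from $e^{-1/x}$. They are closed
under algebraic operations, composition, differentiation and inversion. A
\emph{definable smooth manifold} is one with a finite atlas whose transition
maps are smooth and definable.

\begin{lemma}\label{tame}
Two closed definable smooth $4$-manifolds that are definably homeomorphic are
diffeomorphic.
\end{lemma}

\begin{proof}
Using cut-off functions, embed each manifold smoothly and definably in a
Euclidean space. Whitney's construction \cite[Chapter IV]{Wh} gives a nearby
compact polyhedron whose nearest-point projection to the manifold is a smooth
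triangulation. This projection is definable, so the two polyhedra are definably
homeomorphic. Shiota's o-minimal Hauptvermutung states that definably
homeomorphic compact polyhedra are PL homeomorphic; see \cite{Sh1} and
\cite[Theorem 2.1]{Sh2}. Finally, smooth $4$-manifolds with PL homeomorphic
smooth triangulations are diffeomorphic \cite{Ce,HM}.
\end{proof}

The smooth structure of Step~6 depends only on the data listed below, and all
of them can be chosen definable.
\begin{itemize}
\item The identification $P\cong Q\times Q$ is semialgebraic.
\item The vertex charts of $\Sigma$ and the functions $a,x,b,y,u_k$ are made
from analytic functions and cut-offs.
\item The maps $g$ and $h$ are given by explicit formulas and the inverse
function theorem.
\item The defining functions in Steps 4 and 6 are patched from definable local
ones by finite partitions of unity. In Step~6, choose local defining functions
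whose differentials approximate a fixed framing of the conormal bundle.
\end{itemize}
The symplectic forms need not be definable. This does not matter, since no
chart was obtained from them by a flow or by integration.

The hyperbolic structure of $M$ also has a finite semialgebraic atlas. The
finite branched cover $M\to\Sigma\times\Sigma$ is definable for both atlases.
Triangulate $\Sigma\times\Sigma$ definably, compatibly with its tessellation by
copies of $P$. Over an open simplex, each sheet is a connected component of a
definable set. So for both atlases it is definable and maps definably and
bijectively to the simplex. Hence the identity of $M$ is a definable
homeomorphism between the two structures. By Lemma~\ref{tame}, they are
diffeomorphic.

\begin{proof}[Proof of Theorem \ref{main}]
We have shown that the hyperbolic manifold $M=\Hy^4/\Gamma$, with its standard
smooth structure, has a symplectic form. Since $\Gamma$ is normal in $W$, a
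reflection in $W$ induces an orientation-reversing isometry of $M$. So both
orientations are symplectic, and the same holds for every finite cover of $M$.
By Lemma~\ref{cube}, every manifold in the statement has a finite cover in
common with $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sw}]
A closed oriented hyperbolic $4$-manifold has signature zero, and its Euler
characteristic $e$ is a positive constant times its volume. Hence
$b^+=e/2-1+b_1\ge e/2-1$. The group $\Gamma$ is residually finite, so $M$ has
finite covers with arbitrarily large $b^+$, and they are all symplectic. By
Taubes \cite{Ta}, the canonical spin$^c$ structure of a closed symplectic
$4$-manifold with $b^+>1$ has Seiberg--Witten invariant $\pm1$.
\end{proof}

\begin{remark}
The Euler characteristic gives a check on the tower. A square-root cover along
tori raises the Euler characteristic per sheet by $1/4$ for each double point.
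Counted per sheet over $\Sigma\times\Sigma$, our three configurations have $8$,
$16$ and $4$ double points. The total is $4+2+4+1=11$. On the other hand,
summing over the faces of $P$ gives the orbifold Euler characteristic
\[
1-4+\frac{31}6-\frac73+\frac{35}{144}=\frac{11}{144},
\]
and $\Sigma\times\Sigma$ consists of $144$ copies of $P$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AL} I. Agol and F. Lin, \emph{Hyperbolic four-manifolds with vanishing
Seiberg--Witten invariants}, in: Characters in low-dimensional topology,
Contemp. Math. 760, Amer. Math. Soc., 2020.

\bibitem{Au} D. Auroux, \emph{Symplectic 4-manifolds as branched coverings of
$\mathbb{CP}^2$}, Invent. Math. 139 (2000), 551--602.

\bibitem{BFS} L. Battista, L. Ferrari and D. Santoro, \emph{Dodecahedral
L-spaces and hyperbolic 4-manifolds}, Comm. Anal. Geom. (2024).

\bibitem{CT} J. Carlson and D. Toledo, \emph{Harmonic mappings of K\"ahler
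manifolds to locally symmetric spaces}, Publ. Math. IH\'ES 69 (1989), 173--201.

\bibitem{Ce} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de
dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.

\bibitem{DM} L. van den Dries and C. Miller, \emph{On the real exponential
field with restricted analytic functions}, Israel J. Math. 85 (1994), 19--56.

\bibitem{Fo} R. H. Fox, \emph{Covering spaces with singularities}, in:
Algebraic geometry and topology, Princeton Univ. Press, 1957, 243--257.

\bibitem{Go1} R. Gompf, \emph{A new construction of symplectic manifolds},
Ann. of Math. 142 (1995), 527--595.

\bibitem{Go2} R. Gompf, \emph{Symplectically aspherical manifolds with
nontrivial $\pi_2$}, Math. Res. Lett. 5 (1998), 599--603.

\bibitem{HM} M. Hirsch and B. Mazur, \emph{Smoothings of piecewise linear
manifolds}, Ann. of Math. Studies 80, Princeton Univ. Press, 1974.

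\bibitem{JT} M. Jacquemet and S. Tschantz, \emph{All hyperbolic Coxeter
$n$-cubes}, J. Combin. Theory Ser. A 158 (2018); arXiv:1803.10462.

\bibitem{Ke} J. K\k{e}dra, \emph{Symplectically hyperbolic manifolds},
arXiv:0711.3828.

\bibitem{Le} C. LeBrun, \emph{Hyperbolic manifolds, harmonic forms, and
Seiberg--Witten invariants}, Geom. Dedicata 91 (2002), 137--154.

\bibitem{LM1} F. Lin and B. Martelli, \emph{Adjunction inequalities and the
Davis hyperbolic four-manifold}, preprint, 2025.

\bibitem{LM2} F. Lin and B. Martelli, \emph{Symplectic four-manifolds and
hyperbolic $\pi$-orbifolds}, arXiv:2610.15698.

\bibitem{Ma} B. Martelli, \emph{Five tori in $S^4$}, arXiv:2401.03460.

\bibitem{Sh1} M. Shiota, \emph{Geometry of subanalytic and semialgebraic sets},
Progr. Math. 150, Birkh\"auser, 1997.

\bibitem{Sh2} M. Shiota, \emph{PL and differential topology in o-minimal
structure}, arXiv:1002.1508.

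\bibitem{St} M. Stover, \emph{A hyperbolic 4-orbifold with underlying space
$\mathbb P^2$}, preprint, 2025.

\bibitem{Ta} C. H. Taubes, \emph{The Seiberg--Witten invariants and symplectic
forms}, Math. Res. Lett. 1 (1994), 809--822.

\bibitem{Vi} E. B. Vinberg, \emph{Hyperbolic reflection groups}, Russian Math.
Surveys 40 (1985), 31--75.

\bibitem{Wh} H. Whitney, \emph{Geometric integration theory}, Princeton Univ.
Press, 1957.

\end{thebibliography}

\end{document}
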